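\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Ex}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\KL}{KL}

\title{Convex Rounding with Value Queries:\\ The Optimal Exponent for Truthful-in-Expectation\\ Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dughmi, Roughgarden and Yan gave a truthful-in-expectation $(1-1/e)$-approximation mechanism for combinatorial auctions under two hypotheses: the valuations are matroid rank sums, and they answer lottery-value queries. We determine what happens without these hypotheses.

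The stronger oracle is unnecessary. We obtain the ratio $1-1/e$, exact truthfulness in expectation, and expected polynomial time from ordinary value queries.

For arbitrary monotone submodular valuations we find the optimal exponent. With $n$ players and $m$ items, our mechanism uses only value queries and loses a factor
\[
\min\bigl\{n^{3-2\sqrt2},\ m^{(2-\sqrt2)/4}\bigr\}\approx\min\{n^{0.172},\ m^{0.146}\}
\]
times $O(\log^3 nm)$. The previous best factor was $O(\min\{n,\sqrt{m/\log m}\})$. We prove that no truthful-in-expectation mechanism with polynomially many value queries improves either exponent.

The mechanisms come from a new convex rounding scheme, which works for every submodular valuation, and from a general method for implementing convex rounding exactly when expected welfare can only be sampled.
\end{abstract}

\section{Introduction}

Algorithmic mechanism design asks how well an optimization problem can be approximated in polynomial time when its input is held by self-interested players. The standard test case is the combinatorial auction, in which $m$ items are divided among $n$ players so as to maximize the sum of their values. Suppose that the valuations are monotone and submodular, and that we access them by \emph{value queries}, each of which returns one player's value for one bundle. Without incentives, the best possible approximation ratio is $1-1/e$~\cite{V08,MSV08}. For universally truthful mechanisms it is $m^{-1/2\pm o(1)}$~\cite{DNS05,D11}.

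Dughmi, Roughgarden and Yan~\cite{DRY11} showed that much more is possible if players maximize their \emph{expected} payoffs. Their \emph{convex rounding} framework chooses a rounding scheme whose expected welfare is a concave function of the fractional allocation, and then maximizes that function exactly. The result is a truthful-in-expectation $(1-1/e)$-approximation mechanism. It requires the valuations to be matroid rank sums or, in the journal version~\cite{DRY16}, sums of gross substitutes. It also requires a \emph{lottery-value oracle}, which returns the exact expected value of a random bundle with independent items.

Each hypothesis left a question. Lottery-value queries are \#P-hard even for matroid rank functions, and the known implementation with value queries is only approximately truthful~\cite{DRVY11}. Can it be made exact? For general submodular valuations, Dughmi and Vondr\'ak~\cite{DV11} proved that some polynomial loss is unavoidable with value queries. Which polynomial? To our knowledge, no mechanism was known to beat the exponents of the deterministic bound $\sqrt m$ or the trivial bound $n$.

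\subsection{Our Contributions}

We answer both questions. Throughout the paper,
\[
\gamma=(\sqrt2-1)^2=3-2\sqrt2,\qquad \nu=\min\{n,\ m^{1/(1+\gamma)}\},
\]
so that $\nu^\gamma=\min\{n^{3-2\sqrt2},m^{(2-\sqrt2)/4}\}$.

First, we show that convex rounding can be implemented with value queries and no loss of truthfulness (Theorem~\ref{thm:framework}). Instead of maximizing the concave objective, we sample from its Gibbs distribution. This is the exact optimum over a suitable range, and it can be sampled exactly from noisy evaluations. In particular, the main theorem of~\cite{DRY11,DRY16} holds in the value oracle model (Theorem~\ref{thm:gs}).

Second, we give a rounding scheme that is convex for \emph{all} submodular valuations. Each player draws a single random shift with a Gaussian tail, which raises or lowers his probabilities for all items together. Averaging over the shift cancels the non-concave part of his expected value. This yields an $\Omega(\nu^{-\gamma}/\log^3 nm)$-approximate mechanism (Theorem~\ref{thm:sub}). It also separates truthfulness in expectation from universal truthfulness, by a polynomial factor, on the full class of submodular valuations.

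Third, we prove a matching lower bound for all truthful-in-expectation mechanisms (Theorem~\ref{thm:lower}). When $n$ and $m$ are polynomially related, the best ratio achievable with polynomially many value queries is therefore $\nu^{-\gamma\pm o(1)}$. We do not determine the lower-order factor. As in~\cite{DRY11}, our running time, individual rationality and non-negativity of payments hold in expectation.

\subsection{Related Work}

For submodular valuations and value queries, Dobzinski, Nisan and Schapira~\cite{DNS05} gave a deterministic mechanism that loses a factor $O(\sqrt m)$, and Qiu and Weinberg~\cite{QW24} improved this to $O(\sqrt{m/\log m})$. We borrow from~\cite{DNS05} the use of a matching for players with small bundles. Scaling down by a logarithmic factor to resolve contention for items appears in Dobzinski, Fu and Kleinberg~\cite{DFK10}. Demand queries are much more powerful than value queries, and our lower bound does not apply to them. With demand queries, Rubinstein and Singla~\cite{RS26} recently gave a universally truthful mechanism that loses only $O(\log\log m)$.

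Our lower bound builds on that of Dughmi and Vondr\'ak~\cite{DV11}. They amplify a symmetry gap~\cite{FMV07,MSV08,V09} along a sequence of hidden bisections and obtain an unspecified positive exponent. Their bound also covers approximately truthful mechanisms, and it has a computational counterpart~\cite{DV12}. We keep the idea of a chain of hidden partitions. The sharp exponent comes from replacing each bisection by many small reweightings.

Huang and Kannan~\cite{HK12} showed that sampling from a Gibbs distribution is a truthful allocation rule. Dughmi, Hartline, Kleinberg and Niazadeh~\cite{DHKN17} combined entropy regularization with Bernoulli factories to obtain exact Bayesian incentive compatibility from samples. In our setting there are exponentially many alternatives, and the temperature must depend on the reports. We pay for this dependence with a variant of the ``lucky winner'' of~\cite{DRY11}. Our sampler combines known tools: grid walks for nearly log-concave functions~\cite{AK91}, Poisson coins~\cite{BPR06}, Bernoulli factories~\cite{NP05,H16}, and the conversion of rapid mixing into perfect sampling~\cite{SJ89,GLMP24}.

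\section{Preliminaries}

\subsection{Combinatorial Auctions and Oracles}

A \emph{valuation} is a monotone function $v:2^{[m]}\to\RR_+$ with $v(\emptyset)=0$. There are $n\ge2$ players with valuations $v_1,\dots,v_n$. An allocation is a tuple of disjoint bundles $(S_1,\dots,S_n)$, and its welfare is $w=\sum_i v_i(S_i)$. We write $V=\sum_i v_i([m])$, which bounds the welfare of every allocation. A mechanism is \emph{$\alpha$-approximate} if its expected welfare is always at least $\alpha$ times the optimum.

Valuations are accessed only through value queries. Running times are also polynomial in the bit length of the answers, and we suppress this dependence. The number of queries made by our mechanisms does not depend on the bit length, and the same query bounds hold for real-valued valuations.

\subsection{Mechanism Design Basics}

A mechanism for a class $\V$ of valuations is \emph{truthful-in-expectation} if, whatever the others report, no player can raise his expected value minus expected payment by reporting another valuation in $\V$. All our classes contain the zero valuation.

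An allocation rule is \emph{maximal in distributional range (MIDR)} if it fixes a set of lotteries over allocations in advance, and samples from one that maximizes expected reported welfare. A fixed mixture of MIDR rules is MIDR. With VCG payments, an MIDR rule is truthful-in-expectation~\cite{DD09}. Payments with the right expectations can be computed from $n$ further runs of the rule and value queries~\cite[Lemma D.1]{DRY11}. It therefore suffices to construct MIDR allocation rules.

\subsection{Submodular Valuations}

For $z\in[0,1]^m$, let $F_v(z)$ be the expected value of a bundle that contains each item $j$ independently with probability $z_j$. We use two standard facts about a submodular valuation $v$ (see~\cite{V08,FMV07}). The derivatives of $F=F_v$ satisfy $F_j\ge0$, $F_{jl}\le0$ and $F_{jj}=0$. Moreover,
\begin{equation}\label{eq:sample}
F_v(z)\ge p\cdot v(S)\qquad\text{whenever $z_j\ge p$ for all $j\in S$.}
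\end{equation}

A \emph{gross substitutes sum} is a non-negative combination of gross substitutes valuations. This class contains the matroid rank sums, and hence the coverage functions.

\begin{fact}[\cite{DRY11,DRY16}]\label{fact:poisson}
If $v$ is a gross substitutes sum, then $G_v(x)=F_v(1-e^{-x_1},\dots,1-e^{-x_m})$ is concave on $\RR_+^m$.\footnote{By~\cite[Section 4.3]{DRY11}, it suffices that each matrix $M_{jl}=v(S+j)+v(S+l)-v(S+j+l)-v(S)$ be positive semi-definite. For gross substitutes, $0\le M_{jl}\le M_{jj}$, and $M_{jl}\ge\min\{M_{jk},M_{kl}\}$ by the triple condition of~\cite{RGP02}. So each relation $\{M_{jl}\ge t\}$ is symmetric and transitive. Its indicator matrix is positive semi-definite, and $M$ is the integral of these matrices over $t>0$.}
\end{fact}

\section{Convex Rounding with Value Queries}\label{sec:framework}

\subsection{Approximately Convex Rounding Schemes}

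Let $m'\in\{m,m+1\}$ and $d=nm'$. The relaxed feasible set is
\[
\R=\Bigl\{x\in\RR_+^{n\times m'}:\ \sum_i x_{ij}\le1\text{ for every column }j\Bigr\}.
\]
A \emph{rounding scheme} $r$ is an algorithm that maps a rational $x\in\R$ to a random allocation. It uses fair coins, runs in worst-case polynomial time, and does not look at the valuations.

\begin{definition}
A rounding scheme $r$ is \emph{$\xi$-convex} for $\V$ if for every profile in $\V^n$ there is a continuous concave function $f:\R\to[0,V]$, its \emph{surrogate}, such that $|\Ex[w(r(x))]-f(x)|\le\xi V$ for all rational $x\in\R$.
\end{definition}

\begin{theorem}\label{thm:framework}
For every rational $\eta\in(0,1/2]$ there is $\xi\ge1/\poly(n,m,1/\eta)$ with the following property. Every $\xi$-convex rounding scheme for $\V$ yields an MIDR allocation rule for $\V$ with expected welfare at least $(1-\eta)^2\max_\R f$. The rule uses only value queries and runs in expected $\poly(n,m,1/\eta)$ time.
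\end{theorem}

The scheme need only be approximately convex, yet the rule is exactly MIDR. Concavity is used to bound the running time, and plays no part in the definition of the range.

\subsection{The Gibbs Allocation Rule}

We first parametrize $\R$ by a cube. Given $u\in[0,1]^{n\times m'}$, sort each column as $u_{(1)j}\le\dots\le u_{(n)j}$, put $u_{(0)j}=0$, and let
\[
x(u)_{ij}=(1-\eta)\bigl(u_{(i)j}-u_{(i-1)j}\bigr)+\frac{\eta}{2n},\qquad \bar g(u)=\frac{f(x(u))}{V}.
\]
The function $\bar g$ is invariant under permutations within columns. It is concave on the convex set $C$ of points with sorted columns, where $x(\cdot)$ is affine. Since $f$ is concave and non-negative, $\max\bar g\ge(1-\eta)\max f/V$.

The $\ell_1$-ball of radius $\eta/2n$ around any $x(u)$ lies in $\R$. Hence the concave function $f/V$, which has values in $[0,1]$, is $(2n/\eta)$-Lipschitz on the image of $x(\cdot)$. The map $x(\cdot)$ is $2$-Lipschitz in $\ell_1$, so $\bar g$ is $(4n/\eta)$-Lipschitz.

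Set
\[
a=\frac{\eta}{\eta+4n(1-\eta)},\qquad B=d\log_2K,\qquad \lambda=\frac Ba,\qquad \xi=\frac1\lambda,
\]
where $K\ge4$ is the least power of two for which $K\ge4nd\lambda/\eta$. Both $K$ and $\lambda$ are $\poly(n,m,1/\eta)$, and $a\le\min\{1/5,\eta/2n\}$. Divide the cube into cells of side $1/K$, and let $\Omega$ be the set of their centers. For $u\in\Omega$ define $g(u)=\Ex[w(r(x(u)))]/V$. (If $V=0$, put $g=\bar g=0$.) Then
\begin{equation}\label{eq:cell}
|g(u)-\bar g(u')|\le2/\lambda\qquad\text{for $u\in\Omega$ and $\|u-u'\|_1\le d/K$.}
\end{equation}
We cannot afford to compute $g(u)$. We can, however, flip a coin of bias $g(u)$: run $r$, query the values of the $n$ bundles, and output heads with probability $w/V$.

For $t\in[0,\lambda]$, let $\pi_t$ be the distribution on $\Omega$ proportional to $e^{tg(u)}$. For any distribution $\pi$ on $\Omega$, let $\KL(\pi)\in[0,B]$ be its relative entropy from the uniform distribution, and put
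\[
\beta(\pi)=\frac34-\frac{(1-a)\KL(\pi)}{4B}\in\Bigl[\frac12,\frac34\Bigr].
\]
Our range contains one lottery $L(\pi)$ for each $\pi$, defined in Algorithm~\ref{alg:gibbs}. It does not depend on the valuations. Our allocation rule outputs a sample from $L(\pi_\lambda)$.

\begin{algorithm}[ht]
\caption{The Lottery $L(\pi)$}\label{alg:gibbs}
\begin{algorithmic}[1]
\STATE With probability $1-\eta$, draw $u\sim\pi$ and return $r(x(u))$.
\STATE Otherwise, flip a coin of bias $\beta(\pi)$. On heads, give all items to a uniformly random player. On tails, allocate nothing.
\end{algorithmic}
\end{algorithm}

The next two lemmas are proved in Appendix~\ref{app:sampling}.

\begin{lemma}\label{lem:gibbs}
Given access to the binary digits of $t\in[0,\lambda]$, we can sample exactly from $\pi_t$ in expected $\poly(n,m,1/\eta)$ time.
\end{lemma}

\begin{lemma}\label{lem:coin}
We can flip a coin of bias exactly $\beta(\pi_\lambda)$ in expected $\poly(n,m,1/\eta)$ time.
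\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:framework}]
The lemmas give the running time. Our choice of $a$ ensures that $\eta(1-a)/(4Bn)=(1-\eta)/\lambda$. So the expected welfare of $L(\pi)$ is
\[
V\Bigl((1-\eta)\Ex_\pi[g]+\frac{\eta\beta(\pi)}{n}\Bigr)
=V\Bigl((1-\eta)\Bigl(\Ex_\pi[g]-\frac{\KL(\pi)}{\lambda}\Bigr)+\frac{3\eta}{4n}\Bigr).
\]
The quantity $\lambda\Ex_\pi[g]-\KL(\pi)$ equals a constant minus the relative entropy of $\pi$ from $\pi_\lambda$. It is therefore maximized at $\pi_\lambda$, and the rule is MIDR. Comparing with the best point mass and using~\eqref{eq:cell}, its welfare is at least
\[
V\Bigl((1-\eta)\max g+\frac\eta{2n}\Bigr)\ge(1-\eta)^2\max f+V\Bigl(\frac{\eta}{2n}-\frac2\lambda\Bigr).
\]
The last term is non-negative because $2/\lambda\le a\le\eta/2n$.
\end{proof}

\section{Combinatorial Auctions}\label{sec:CA}

We now apply the framework to obtain our two mechanisms.

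\begin{theorem}\label{thm:gs}
For every $\epsilon>0$ there is a truthful-in-expectation mechanism for gross substitutes sums that uses only value queries, runs in expected $\poly(n,m,1/\epsilon)$ time, and is $(1-\epsilon)(1-(1-1/n)^n)$-approximate. In particular, there is a $(1-1/e)$-approximate such mechanism that runs in expected $\poly(n,m)$ time.
\end{theorem}

\begin{theorem}\label{thm:sub}
There is a truthful-in-expectation mechanism for submodular valuations that uses only value queries, runs in expected $\poly(n,m)$ time, and is $\Omega(\nu^{-\gamma}/\log^3 nm)$-approximate.
\end{theorem}

We prove Theorem~\ref{thm:gs} as a warm-up. For Theorem~\ref{thm:sub}, we define the Gaussian rounding scheme in Section~\ref{sec:gauss}. We show that its surrogate is concave in Section~\ref{sec:concave}, and we bound its error and its welfare in Section~\ref{sec:approx}.

\subsection{Warm-up: Gross Substitutes Sums}

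\begin{proof}[Proof of Theorem~\ref{thm:gs}]
We rescale the Poisson rounding scheme of~\cite{DRY11}. Independently for each item $j$, give $j$ to player $i$ with probability $z_{ij}=1-(1-1/n)^{nx_{ij}}$. Jensen's inequality gives $\sum_i z_{ij}\le1$. The expected welfare is $f(x)=\sum_iG_{v_i}(\theta x_i)$ with $\theta=-n\ln(1-1/n)$, which is concave by Fact~\ref{fact:poisson}. Rounding each $z_{ij}$ down to a dyadic rational within $\xi/nm$ gives a $\xi$-convex scheme with surrogate $f$.

At an optimal integral allocation, \eqref{eq:sample} shows that $f$ is at least $1-(1-1/n)^n$ times the optimum. Now apply Theorem~\ref{thm:framework} with $\eta\le\epsilon/2$. Since $(1-1/n)^n\le e^{-1-1/2n}$, the choice $\epsilon=1/10n$ gives ratio at least $1-1/e$.
\end{proof}

The ratio $1-1/e$ is optimal even for explicit coverage valuations, unless $P=NP$~\cite{KLMM08}.

\subsection{The Gaussian Rounding Scheme}\label{sec:gauss}

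The scheme has an integer parameter $k$ with $3\le k\le n+1$, and it competes with allocations that serve at most $k$ players. Let $\alpha=\sqrt{\ln k}>1$, and write $t_+=\max\{t,0\}$. Define a probability density $\rho$ on $\RR$ and an increasing function $\psi:\RR\to(0,1)$ by
\[
\rho(b)\propto e^{b/\alpha-b_+^2},\qquad \psi=1-e^{-\Psi},\qquad \Psi(s)=\frac1{\alpha k}\int_{-\infty}^s e^{t/\alpha+t_+^2/2}\,dt .
\]
Let $a:[0,1]\to[0,\alpha]$ be the increasing function determined by
\[
\int_0^{a(y)}e^{t^2+3t/\alpha}\,dt=y\int_0^{\alpha}e^{t^2+3t/\alpha}\,dt .
\]
These functions are chosen so that
\begin{equation}\label{eq:ode}
\frac{\rho'(b)}{\rho(b)}=\frac1\alpha-2b_+,\qquad
\frac{\psi''(s)}{\psi'(s)}\le\frac1\alpha+s_+,\qquad
a''=-\Bigl(2a+\frac3\alpha\Bigr)(a')^2 .
\end{equation}
The function $\psi$ is twice continuously differentiable, with bounded first and second derivatives.

We use $m+1$ columns, indexed $0,\dots,m$. Column $0$ controls which players take part. Algorithm~\ref{alg:gauss} gives the scheme; its parameter $D=O(\log nm)$ is fixed in Section~\ref{sec:approx}.

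\begin{algorithm}[ht]
\caption{The Gaussian Rounding Scheme}\label{alg:gauss}
\begin{algorithmic}[1]
\STATE Given $x\in\R$, let $q_i=\min\{1,kx_{i0}\}$. If $q_i>0$, let $y_{ij}=\min\{1,x_{ij}/q_i\}$ for $j\in[m]$.
\STATE Independently for each player $i$, make $i$ \emph{active} with probability $q_i$ and draw $b_i\sim\rho$.
\STATE Let $z_{ij}=\psi(a(y_{ij})+b_i)/D$ if $i$ is active, and $z_{ij}=0$ otherwise.
\STATE If $\sum_i z_{ij}>1$ for some $j$, declare an \emph{overload} and allocate nothing.
\STATE Otherwise, independently for each item $j$, give $j$ to player $i$ with probability $z_{ij}$.
\end{algorithmic}
\end{algorithm}

The surrogate is the expected welfare computed as if overloads did not matter:
\[
f(x)=\sum_i q_i\,h_{v_i}(y_i),\qquad
h_v(y)=\Ex_{b\sim\rho}\Bigl[F_v\Bigl(\frac{\psi(a(y_1)+b)}{D},\dots,\frac{\psi(a(y_m)+b)}{D}\Bigr)\Bigr].
\]
Terms with $q_i=0$ are zero.

\subsection{Convexity for Submodular Valuations}\label{sec:concave}

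\begin{lemma}\label{lem:concave}
If $v$ is submodular, then $h_v$ is concave on $[0,1]^m$. If all the $v_i$ are submodular, then $f$ is concave on $\R$.
\end{lemma}

\begin{proof}
Absorb the factor $1/D$ into $\psi$; this preserves~\eqref{eq:ode}. For a vector $\mathbf a\in\RR_+^m$, let
\[
H(\mathbf a)=\int\rho(b)\,F\bigl(\psi(a_1+b),\dots,\psi(a_m+b)\bigr)\,db,\qquad F=F_v.
\]
Write $\psi_j'$ and $\psi_j''$ for the derivatives of $\psi$ at $a_j+b$. Then $\partial_jH=\int\rho F_j\psi_j'\ge0$, and for every $\mathbf e\in\RR^m$,
\[
\mathbf e^T\nabla^2H\,\mathbf e=\int\rho\Bigl(\sum_{j,l}F_{jl}\psi'_j\psi'_le_je_l+\sum_jF_j\psi_j''e_j^2\Bigr)db .
\]
Since $F_{jl}\le0$ and $-e_je_l\le(e_j^2+e_l^2)/2$, the first sum is at most
\[
-\sum_je_j^2\psi_j'\sum_lF_{jl}\psi_l'=-\sum_je_j^2\psi_j'\,\frac{dF_j}{db}.
\]
We integrate this term by parts in $b$. The boundary terms vanish, because $\rho\to0$ while $\psi'$ and $F_j$ are bounded. We obtain
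\[
\mathbf e^T\nabla^2H\,\mathbf e\le\sum_je_j^2\int\rho F_j\psi_j'\Bigl(\frac{\rho'}{\rho}+2\frac{\psi_j''}{\psi_j'}\Bigr)db
\le\sum_je_j^2\Bigl(2a_j+\frac3\alpha\Bigr)\partial_jH .
\]
The last step uses~\eqref{eq:ode} and $(a_j+b)_+\le a_j+b_+$. Now $h_v(y)=H(a(y_1),\dots,a(y_m))$. By the chain rule and~\eqref{eq:ode},
\[
\mathbf e^T\nabla^2h_v\,\mathbf e\le\sum_je_j^2\,\partial_jH\cdot\Bigl(\Bigl(2a(y_j)+\frac3\alpha\Bigr)a'(y_j)^2+a''(y_j)\Bigr)=0 .
\]

For the second claim, extend $h_v$ to $\RR_+^m$ by truncating each coordinate at $1$. The extension is concave, non-decreasing, non-negative and bounded. Its perspective $q\,h_v(x/q)$ is therefore jointly concave in $(q,x)$, non-decreasing in $q$, and continuous at $q=0$. Substituting the concave function $q_i=\min\{1,kx_{i0}\}$ preserves concavity.
\end{proof}

\subsection{The Approximation Guarantee}\label{sec:approx}

A player with a small share $y$ of an item should use little of it on average. A player with the full share should often receive a large part of it. The next lemma gives both properties, and it is where $\gamma$ appears.

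\begin{lemma}\label{lem:est}
For $b\sim\rho$ and $y\in[0,1]$,
\[
\Ex[\psi(a(y)+b)]=O(1/k+\alpha^2y),\qquad \Ex[\psi(a(1)+b)]=\Omega(k^{-\gamma}/\alpha^4).
\]
\end{lemma}

\begin{proof}
The normalizing constant of $\rho$ is $\Theta(\alpha)$, and $\psi(s)\le\Psi(s)\le k^{-1}e^{s/\alpha+s_+^2/2}$. Let $a=a(y)\in[0,\alpha]$. The identity $(a+b_+)^2/2-b_+^2=a^2-(a-b_+)^2/2$ gives
\[
\Ex[\psi(a+b)]\le O\Bigl(\frac{e^{a^2}}{\alpha k}\Bigr)\int e^{2b/\alpha-(a-b_+)^2/2}\,db=O\Bigl(\frac{e^{a^2}}k\Bigr).
\]
Here the integral is at most $\alpha/2$ over $b<0$, and $O(1)$ over $b>0$. The first bound follows because
\[
e^{a^2}-1\le2\alpha\int_0^ae^{t^2}dt\le2\alpha y\int_0^\alpha e^{t^2+3t/\alpha}dt\le2e^3\alpha^2ky.
\]

For the second bound, note that $a(1)=\alpha$ and
\[
\Psi(\sqrt2\alpha)\ge\frac1{\alpha k}\int_0^{\sqrt2\alpha}\frac{t}{\sqrt2\alpha}\,e^{t^2/2}dt=\frac{k-1}{\sqrt2\alpha^2k}.
\]
So $\psi(\alpha+b)=\Omega(\alpha^{-2})$ whenever $b\ge b_0=(\sqrt2-1)\alpha$. Integrating $\rho$ over $[b_0,b_0+1/\alpha]$ shows that this event has probability $\Omega(e^{-b_0^2}/\alpha^2)=\Omega(k^{-\gamma}/\alpha^2)$.
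\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Take $\eta=1/2$, and let $\xi$ be given by Theorem~\ref{thm:framework}. For each item $j$, the quantity $D\sum_iz_{ij}$ is a sum of independent variables in $[0,1]$. We have $\sum_iq_i\le k$ and $\sum_iq_iy_{ij}\le1$, so by Lemma~\ref{lem:est} its mean is $O(\log k)$. If $D$ is at least six times this mean, the Chernoff bound shows that the sum exceeds $D$ with probability at most $2^{-D}$. We can therefore fix $D=O(\log nm)$, independently of $x$, so that an overload has probability at most $\xi/2$.

Condition on the $z_{ij}$. If there is no overload, the expected welfare is $\sum_iF_{v_i}(z_i)$. This sum always lies in $[0,V]$, and its expectation is $f(x)$. So the expected welfare is within $\xi V/2$ of $f(x)$. Appendix~\ref{app:precision} implements the scheme in finite precision with total error $\xi V$. By Lemma~\ref{lem:concave}, that implementation is $\xi$-convex.

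Consider an allocation with at most $k$ non-empty bundles $S_i$. For these players set $x_{i0}=1/k$ and $x_{ij}=1$ for $j\in S_i$, and set all other entries to zero. By~\eqref{eq:sample} and Lemma~\ref{lem:est},
\[
f(x)\ge\frac{\Ex[\psi(a(1)+b)]}{D}\sum_iv_i(S_i)=\Omega\Bigl(\frac{k^{-\gamma}}{\log^3nm}\Bigr)\sum_iv_i(S_i).
\]
Theorem~\ref{thm:framework} gives an MIDR rule with at least a quarter of this welfare.

Choose $k=\max\{3,\lceil\nu\rceil\}$. With probability $1/2$ run this rule. Otherwise output a maximum-weight matching of players to single items, which is also MIDR and needs $nm$ value queries. If $\nu=n$, then $k\ge n$ and we are done. Otherwise $m/k\le\nu^\gamma$. In an optimal allocation, fewer than $k$ players receive more than $m/k$ items, and the first rule competes with their total value. Each remaining player has an item worth at least $\nu^{-\gamma}$ times his bundle, by subadditivity, so the matching competes with the rest.
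\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For every $\epsilon>0$ there is $\epsilon'>0$ such that the following holds whenever $\nu$ is sufficiently large. If a truthful-in-expectation mechanism for submodular valuations is $\nu^{-\gamma+\epsilon}$-approximate, then on some input its allocation rule makes more than $\exp(\nu^{\epsilon'})$ value queries in expectation.
\end{theorem}

We assume nothing about individual rationality or about how the payments are computed.

The proof compares two kinds of player. A player who regards all items as identical gets little utility, because on average he receives only $O(m/n)$ items. Players who want random $1/n$ fractions of the items can all be served well at once. We join the two kinds by a chain of valuations along which utility barely increases. Each link either lowers the valuation pointwise or changes it in a way that value queries cannot detect.

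Section~\ref{sec:utility} proves these two rules for utilities, and Section~\ref{sec:step} constructs one undetectable step. Section~\ref{sec:instance} defines the instances, Section~\ref{sec:chain} builds the chain, and Section~\ref{sec:finish} completes the proof.

\subsection{Utilities}\label{sec:utility}

Fix a truthful-in-expectation mechanism whose allocation rule $\A$ makes at most $q$ queries in expectation on every input. Fix also a distribution $\D$ over valuations. Let $i$ be a uniformly random player, draw the other valuations $v_{-i}$ independently from $\D$, and let $\tau$ be uniform in $[0,1]$. For a submodular valuation $v$, define
\[
U(v)=\Ex\bigl[v(\A_i(\tau v,v_{-i}))\bigr].
\]
When $v$ is itself random, it is independent of $i$, $v_{-i}$ and $\tau$.

\begin{lemma}\label{lem:utility}
Let $v$ and $v'$ be submodular valuations.
\begin{enumerate}
\item[(a)] If $v\ge v'-\Delta$ pointwise, then $U(v)\ge U(v')-\Delta$.
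\item[(b)] Suppose that $v$ and $v'$ are random and bounded by $H$, and that $\Pr[v(S)\ne v'(S)\mid v]\le\beta$ for every fixed $S$. Then $\Ex[U(v)]\ge\Ex[U(v')]-(q+1)\beta H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $i$ and $v_{-i}$. By truthfulness, the expected utility of a truthful player with valuation $\tau v$ is convex in $\tau$, with subgradient $\Ex[v(\A_i(\tau v,v_{-i}))]$. Integrating, $U(v)$ is the average utility of $v$ minus that of the zero valuation. A player with valuation $v$ can report $v'$, and he then gets at least the utility of $v'$ minus $\Delta$.

(b) Run $\A$ on $\tau v$ and on $\tau v'$ with the same coins. Given $v$, the first run is independent of $v'$. By a union bound, with probability at least $1-(q+1)\beta$ the two valuations agree on all sets queried in that run and on the bundle it gives to $i$. In that case the two runs give the same bundle, with the same value.
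\end{proof}

\subsection{One Hidden Step}\label{sec:step}

Fix $\delta\in(0,1/25)$, and let $\kappa>0$ be small. For $p\in[1/2,1-\delta]$ and $\xi>0$, define
\[
\epsilon_p=\kappa\,\frac{1-p}{2-p},\qquad P_\xi(x)=(x+\xi)^p-\xi^p .
\]
For $x>0$ and $|d|\le x$, define
\[
\Phi(x,d)=y^p+py^{p-1}(x-y),\qquad\text{where }y=\max\Bigl\{x,\frac{x+|d|}{1+\kappa^3}\Bigr\}.
\]
Thus $\Phi$ is the tangent to the $p$th power at $y$, evaluated at $x$. In particular $\Phi(x,d)\ge x^p$. Finally, let $W_\xi(x,d)=\Phi(x+\xi,d)-\xi^p$.

\begin{lemma}\label{lem:step}
There are $R=R(\kappa,\delta)>1$ and numbers $M_p\ge1$ with $\ln M_p=\frac{p\epsilon_p^2}{2(1-p)}+O(\kappa^3)$, such that for all $p\in[1/2,1-\delta]$ and $\xi>0$:
\begin{enumerate}
\item[(a)] For weights $\omega_j\ge0$ and signs $\sigma_j$, the map $S\mapsto W_\xi\bigl(\sum_{j\in S}\omega_j,\sum_{j\in S}\sigma_j\omega_j\bigr)$ is a submodular valuation.
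\item[(b)] $W_\xi(x,d)=P_\xi(x)$ whenever $|d|\le\kappa^3(x+\xi)$.
\item[(c)] $W_\xi(x,d)\ge P_{R\xi}(x+\epsilon_pd)/M_p$ whenever $|d|\le x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) holds because the tangent point is then $x+\xi$.

(a) Regard $\Phi$ as a function of $a=x+d$ and $b=x-d$. In the set function, $a$ and $b$ are affine in the indicator of $S$, with non-negative coefficients. So it suffices to show that $\Phi$ is continuously differentiable, with non-negative first partials and, piecewise, non-positive second partials.

Let $\chi(t)=t^p$. Where $y=x$ we have $\Phi=\chi((a+b)/2)$, and the signs are clear. By symmetry, the remaining case is $y=\mu a>x$ with $\mu=1/(1+\kappa^3)$. There
\[
\Phi_a=\tfrac12\chi'(y)+\mu\chi''(y)(x-y)\ge0,\qquad \Phi_b=\tfrac12\chi'(y)\ge0 .
\]
Both equal $\chi'(x)/2$ on the boundary $y=x$, so the gradient is continuous. Also $\Phi_{bb}=0$ and $\Phi_{ab}=\mu\chi''(y)/2\le0$. Since $\chi'''>0$,
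\[
\Phi_{aa}=\mu(1-\mu)\chi''(y)+\mu^2\chi'''(y)(x-y)\le0 .
\]

(c) Write $\epsilon=\epsilon_p$ and $\theta=1-\epsilon/(1-p)$. We first show that
\begin{equation}\label{eq:amgm}
\Phi(x,d)\ge(x+\epsilon d)^p/M',\qquad\text{where } M'=(1+\kappa^3)(1-\epsilon)\theta^{p-1}.
\end{equation}
By homogeneity take $x=1$. Then $\Phi=y^{p-1}(p+(1-p)y)$, and $1+\epsilon d\le(1+\kappa^3)(1-\epsilon+\epsilon y)$. The weighted AM--GM inequality gives
\[
(1-\epsilon+\epsilon y)^p(\theta y)^{1-p}\le p(1-\epsilon+\epsilon y)+(1-p)\theta y=(1-\epsilon)\bigl(p+(1-p)y\bigr),
\]
which proves~\eqref{eq:amgm}. The case $d=0$ shows that $M'\ge1$. Put $M_p=(1+\kappa^3)M'$. Since $\epsilon/(1-p)\le\kappa$, Taylor expansion gives the stated value of $\ln M_p$. In particular $M_p\le2$ for small $\kappa$.

Let $Y=4\kappa^{-6}$ and $R=2^{1/\delta}(1+Y)$. By homogeneity take $\xi=1$, and write $z=x+\epsilon d\le2x$. If $z\ge Y$, then $z^p\ge2\kappa^{-3}$, and~\eqref{eq:amgm} gives
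\[
W_1(x,d)\ge z^p/M'-1\ge z^p/M_p\ge P_R(z)/M_p .
\]
If $z<Y$, then
\[
W_1(x,d)\ge P_1(z/2)\ge p(1+Y)^{p-1}z/2\ge pR^{p-1}z\ge P_R(z).\qedhere
\]
\end{proof}

\subsection{The Hard Instances}\label{sec:instance}

Let $p_0=2-\sqrt2$ and $c=\sqrt2-1$. Then $c(1-p_0)=\gamma$, and $p/(2-p)\ge c$ for all $p\in[p_0,1]$.

Take $1/\kappa$ to be an integer, and let $T\to\infty$ through the multiples of $2/\kappa$. Let $1/N$ be the probability that $T$ independent uniform signs sum to exactly $\kappa T$. Then $N\le2^T$. By Stirling's formula, $\ln N=(\kappa^2/2+O(\kappa^4))T+O(\ln T)$, and consecutive values of $N$ differ by a bounded factor. Define
\[
\Lambda_p=(1+\epsilon_p)^{(1+\kappa)T/2}(1-\epsilon_p)^{(1-\kappa)T/2}.
\]
We have $\ln\Lambda_p=(\kappa\epsilon_p-\epsilon_p^2/2+O(\kappa^3))T$, and so
\[
\ln\bigl(\Lambda_p^pM_p^{-T}\bigr)=\Bigl(p\kappa\epsilon_p-\frac{p(2-p)}{2(1-p)}\epsilon_p^2+O(\kappa^3)\Bigr)T
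=\Bigl(\frac{p(1-p)}{2-p}+O(\kappa)\Bigr)\frac{\kappa^2T}2 .
\]
The maximum of $p(1-p)/(2-p)$ is $\gamma$, attained at $p_0$. Fix $\kappa$ so small that, for all large $T$,
\begin{equation}\label{eq:gain}
\Lambda_p\ge1\quad\text{and}\quad\Lambda_p^pM_p^{-T}\ge N^{c(1-p)-\delta}\qquad\text{for all }p\in[p_0,1-\delta].
\end{equation}
Next fix a constant $L\ge2$ such that $(4R)^T\le N^L$ for large $T$. Let $\zeta=2\delta/L^2$, and fix an integer $Q\ge(L+1/\zeta+1)/\delta$. All these constants depend only on $\delta$. Set
\[
n=\lfloor N^Q\rfloor,\qquad s=N^{\gamma Q},\qquad m=\lceil ns\rceil .
\]

Our valuations are concave functions of cardinality. They are linear on small bundles and grow like a $p_0$th power on large ones, with a gradual transition in between. Let $\ell:\RR\to\RR$ be the concave function with $\ell(0)=0$ and $\ell'(x)=\min\{1,\max\{p_0,1-\zeta x\}\}$. For $k=0,\dots,Q$ and $z>0$, put
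\[
x_k(z)=\log_N(z/s)+c(Q-k),\qquad p_k(z)=\ell'(x_k(z)),\qquad
\phi_k(z)=s\,N^{\ell(x_k(z))-c(Q-k)-3\delta k},
\]
and let $\phi_k(0)=0$. We have $\phi_k'(z)=p_k(z)\phi_k(z)/z$, and both $p_k(z)$ and $\phi_k(z)/z$ are non-increasing. So $\phi_k$ is increasing and concave. Since $\ell(x)\le x$, we also have $\phi_k(z)\le z$.

Write $p=p_k(z)$. Because $\ell'$ is $\zeta$-Lipschitz and $\ell$ is concave, respectively,
\begin{align}
\phi_k(z')&\ge N^{-\delta}\phi_k(z)\,(z'/z)^p\qquad\text{for }N^{-L}\le z'/z\le N^L,\label{eq:tangent}\\
\phi_{k+1}(z)&\le N^{c(1-p)-3\delta}\phi_k(z).\label{eq:growth}
\end{align}
Finally, $\ell(x)\le p_0x+1/\zeta$ for $x\ge0$, and $c(1-p_0)=\gamma$. Hence
\begin{equation}\label{eq:ends}
\phi_0(s)\le N^{1/\zeta},\qquad\phi_Q(s)=N^{(\gamma-3\delta)Q}.
\end{equation}

Let $A_0=[m]$, and let $A_{k+1}$ keep each item of $A_k$ independently with probability $1/N$. Define the random valuations $v^k(S)=\phi_k(|S\cap A_k|)$. A draw from $\D$ is $\tau v^0$ or $\tau v^Q$, with probability $1/2$ each, where $\tau$ is uniform in $[0,1]$. Each player has his own independent sets $A_k$.

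\subsection{The Chain of Valuations}\label{sec:chain}

\begin{lemma}\label{lem:phase}
If $q\le e^{\sqrt N}$ and $T$ is large, then $\Ex[U(v^k)]\ge\Ex[U(v^{k+1})]-N^L-1$ for all $k<Q$.
\end{lemma}

\begin{proof}
Condition on $A_k$. Draw independent uniform signs $\sigma_{j,t}$ for $j\in[m]$ and $t\in[T]$, and realize $A_{k+1}$ as the set of $j\in A_k$ with $\sum_t\sigma_{j,t}=\kappa T$.

We treat each scale of bundle size separately. Let $Z$ be the set of numbers $z\in\{N^L,2N^L,4N^L,\dots\}$ with $z\le m$ and $p_k(z)\le1-\delta$. Let $J=|Z|+1=O(\log N)$. For $z\in Z$, use the exponent $p=p_k(z)$ and define
\begin{gather*}
\omega_t(S)=\sum_{j\in S\cap A_k}\ \prod_{t'\le t}(1+\epsilon_p\sigma_{j,t'}),\qquad
d_t(S)=\sum_{j\in S}\sigma_{j,t}\,\omega_{t-1}(\{j\}),\\
\xi_t=zR^{t-T},\qquad h=N^{-\delta}\phi_k(z)z^{-p},\qquad H=\phi_k(zN^L),\\
u_t^z(S)=\min\bigl\{H,\ hM_p^{-t}P_{\xi_t}(\omega_t(S))\bigr\},\\
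\hat u_t^z(S)=\min\bigl\{H,\ hM_p^{1-t}W_{\xi_{t-1}}(\omega_{t-1}(S),d_t(S))\bigr\}.
\end{gather*}
Let $u_t=(v^k+\sum_{z\in Z}u_t^z)/J$ and $\hat u_t=(v^k+\sum_{z\in Z}\hat u_t^z)/J$. Truncating a submodular valuation at a constant preserves submodularity. By Lemma~\ref{lem:step}(a), all these functions are therefore submodular valuations. They are bounded by $mN^L$.

\medskip\noindent\emph{The start: $u_0\le v^k$.}
Fix $z\in Z$ and let $y=|S\cap A_k|$. We show that $u_0^z(S)\le\phi_k(y)$. If $y\ge zN^L$, this follows from the cap $H$. If $\xi_0\le y\le zN^L$, then $hP_{\xi_0}(y)\le hy^p\le\phi_k(y)$ by~\eqref{eq:tangent}, since $\xi_0\ge zN^{-L}$. If $y<\xi_0$, then by~\eqref{eq:tangent} and concavity,
\[
hP_{\xi_0}(y)\le h\xi_0^{p-1}y\le\phi_k(\xi_0)\,y/\xi_0\le\phi_k(y).
\]

\medskip\noindent\emph{The steps.}
Since $\omega_t=\omega_{t-1}+\epsilon_pd_t$, Lemma~\ref{lem:step}(c) gives $\hat u_t\ge u_t$. Now condition on the signs before step $t$, which determine $u_{t-1}$. Fix $S$ and $z$, and let $x=\omega_{t-1}(S)$. Every item has weight at most $2^T$, and $\xi_{t-1}\ge N^LR^{-T}\ge4^T$. If $x=0$ then $d_t(S)=0$. Otherwise, Hoeffding's inequality and $(x+\xi)^2\ge4x\xi$ give
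\[
\Pr\bigl[|d_t(S)|>\kappa^3(x+\xi_{t-1})\bigr]\le2\exp\Bigl(-\frac{\kappa^6(x+\xi_{t-1})^2}{2\cdot2^Tx}\Bigr)\le2e^{-2\kappa^6N}.
\]
By Lemma~\ref{lem:step}(b), $\hat u_t(S)\ne u_{t-1}(S)$ with probability at most $2Je^{-2\kappa^6N}$. For large $T$, the two parts of Lemma~\ref{lem:utility} give
\[
\Ex[U(u_{t-1})]\ge\Ex[U(\hat u_t)]-1/T\ge\Ex[U(u_t)]-1/T .
\]

\medskip\noindent\emph{The end: $u_T\ge v^{k+1}-N^L$.}
Let $y=|S\cap A_{k+1}|$. If $y<N^L$, the claim follows from $\phi_{k+1}(y)\le y$. Otherwise choose $z\in\{N^L,2N^L,4N^L,\dots\}$ with $z\le y<2z$, and let $p=p_k(z)$. By concavity and~\eqref{eq:growth},
\begin{equation}\label{eq:target}
v^{k+1}(S)\le2N^{c(1-p)-3\delta}\phi_k(z).
\end{equation}
If $p>1-\delta$, the right side is at most $2N^{-2\delta}\phi_k(z)\le v^k(S)/J\le u_T(S)$.

If $p\le1-\delta$, then $z\in Z$. Each item of $A_{k+1}$ has final weight $\Lambda_p\ge1$, and $\xi_T=z$. Hence
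\[
P_{\xi_T}(\omega_T(S))\ge P_z(\Lambda_pz)\ge(2^p-1)(\Lambda_pz)^p\ge0.4\,(\Lambda_pz)^p .
\]
Also $H\ge N^{pL-\delta}\phi_k(z)\ge N\phi_k(z)$ by~\eqref{eq:tangent}. So~\eqref{eq:gain} gives $u_T^z(S)\ge0.4\,N^{c(1-p)-2\delta}\phi_k(z)$. Since $N^\delta\ge5J$ for large $T$, the term $u_T^z(S)/J$ is at least the right side of~\eqref{eq:target}.

\medskip
The lemma follows by applying Lemma~\ref{lem:utility}(a) at the start and the end, and summing over the $T$ steps.
\end{proof}

\subsection{Completing the Proof}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Consider the instances of Section~\ref{sec:instance}, with all $n$ valuations drawn independently from $\D$, and suppose that $q\le e^{\sqrt N}$.

A uniformly random player receives at most $m/n$ items in expectation. Conditioned on having a valuation of the form $\tau v^0$, he receives at most $2m/n\le4s$. By Jensen's inequality and~\eqref{eq:ends},
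\[
U(v^0)\le\phi_0(4s)\le4N^{1/\zeta}.
\]
Lemma~\ref{lem:phase} then gives $\Ex[U(v^Q)]\le4N^{1/\zeta}+Q(N^L+1)$. Since $\tau\le1$, the expected welfare of the mechanism is at most
\[
\frac n2\bigl(U(v^0)+\Ex[U(v^Q)]\bigr)=O\bigl(nN^{L+1/\zeta}\bigr).
\]

To bound the optimum, give each player the items that lie in his set $A_Q$ and in no other player's. Their number is binomial with mean $mN^{-Q}(1-N^{-Q})^{n-1}\ge s/2e$. For large $T$ it is at least $s/10$ with probability at least $1/2$. Each player has a valuation of the form $\tau v^Q$ with probability $1/2$, independently of the sets. So the expected optimum is $\Omega(n\phi_Q(s))=\Omega(nN^{(\gamma-3\delta)Q})$. By the choice of $Q$, the approximation ratio of the mechanism is $O(N^{-(\gamma-4\delta)Q})$.

For general $n$ and $m$, choose the largest admissible $T$ with $N^Q\le\nu$. Then $N^Q=\Omega(\nu)$. The instance above has at most $\nu$ players and at most $\lceil\nu^{1+\gamma}\rceil$ items, so we can pad it with zero valuations and worthless items. Taking $\delta<\epsilon/5$ and $\epsilon'=1/(3Q)$ proves the theorem.
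\end{proof}

\appendix

\section{Sampling the Gibbs Lottery}\label{app:sampling}

We use the notation of Section~\ref{sec:framework} and three published results.

\begin{fact}[Isoperimetry~\cite{LS93}]\label{fact:iso}
Let $\mu$ be a log-concave probability measure on a convex body of diameter at most $\Delta$. If measurable sets $S_1,S_2,S_3$ partition the body, and $S_1,S_2$ are at distance at least $s$, then $\mu(S_3)\ge(s/\Delta)\min\{\mu(S_1),\mu(S_2)\}$.
\end{fact}

\begin{fact}[Conductance~\cite{SJ89}]\label{fact:mix}
Consider a lazy reversible Markov chain with stationary distribution $\pi$ and conductance $\varphi$. From any start, its law $\mu_T$ after $T$ steps satisfies $|\mu_T(u)/\pi(u)-1|\le(1-\varphi^2/2)^T/\min\pi$ for every state $u$.
\end{fact}

\begin{fact}[Linear Bernoulli factory~\cite{H16}]\label{fact:huber}
Let $C>1$ and $\epsilon>0$ be known. Given independent flips of a coin of unknown bias $p$ with $Cp\le1-\epsilon$, one can flip a coin of bias exactly $Cp$, using $O(C/\epsilon)$ flips in expectation.
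\end{fact}

\subsection{Proof of Lemma~\ref{lem:gibbs}}

\paragraph{The chain.}
At $u\in\Omega$, stay put with probability $1/2$. Otherwise propose one of the $2d$ adjacent grid points $u'$ uniformly at random, and stay put if $u'\notin\Omega$. Let $M=\lceil\lambda\rceil^2$. In a \emph{trial}, flip $M$ coins of bias $g(u)$ and $M$ of bias $g(u')$, let $X$ and $X'$ be the two fractions of heads, and veto the move with probability $(X-X')_+$. Perform a Poisson number of independent trials, with mean $t$, and move if none of them vetoes. The acceptance probability is
\[
A(u,u')=\exp\bigl(-t\,\Ex[(X-X')_+]\bigr).
\]
Thus $A(u,u')/A(u',u)=e^{t(g(u')-g(u))}$, and the chain is reversible with respect to $\pi_t$. By~\eqref{eq:cell} and $\xi$-convexity, $|g(u)-g(u')|\le3/\lambda$. The standard deviation of $X-X'$ is at most $1/\lambda$. Hence $A(u,u')\ge e^{-4}$. A step takes expected polynomial time.

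\paragraph{Mixing.}
The chain commutes with permutations within columns, so it induces a reversible chain on their orbits. We bound the conductance of the induced chain.

Let $\mu$ be the probability measure on the cube with density proportional to $e^{t\bar g}$. By~\eqref{eq:cell}, this density is $\Theta(K^d\pi_t(u))$ throughout the cell of $u$. Conditioned on the sorted region $C$, the measure is log-concave, and every permutation-invariant set has the same measure as before.

Let $W\subseteq\Omega$ be invariant, and let $\widetilde W$ be the union of its cells. Apply Fact~\ref{fact:iso} on $C$, with $S_2$ the complement of $\widetilde W$ and $S_3$ the points of $\widetilde W$ within distance $s$ of $S_2$. Divide by $s$ and let $s\to0$. The facet between adjacent cells $u\in W$ and $u'\notin W$ contributes $O(K\pi_t(u))$, so
\[
\sum_{\substack{u\in W,\ u'\notin W\\ \text{adjacent}}}\pi_t(u)=\Omega\Bigl(\frac1{K\sqrt d}\Bigr)\min\{\pi_t(W),1-\pi_t(W)\}.
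\]
Each such transition has probability at least $e^{-4}/4d$. The conductance is therefore $\Omega(K^{-1}d^{-3/2})$.

Start the chain from the uniform distribution on $\Omega$. Its law $\mu_T$ is then invariant, so bounds for orbits transfer to points. We have $\min\pi_t\ge e^{-\lambda-B}$. By Fact~\ref{fact:mix}, for any $\delta\in(0,1)$, some $T=\poly(n,m,1/\eta,\log(1/\delta))$ gives $\mu_T\le(1+\delta)\pi_t$ pointwise.

\paragraph{Exactness.}
We finish with a rare brute-force correction, as in~\cite{SJ89,GLMP24}. With probability $1-\delta$, output the state after $T$ steps. With probability $\delta$, sample from
\[
\frac{\pi_t-(1-\delta)\mu_T}{\delta},
\]
which is a probability distribution by the pointwise bound. The output has law exactly $\pi_t$.

To implement the second branch, query every bundle, and compute every $g(u)$ by enumerating the coins of $r$. We can then compute the transition matrix, $\pi_t$ and $\mu_T$ to any desired precision. The cumulative probabilities of the displayed distribution take time $E\cdot\poly(T,\log(1/\delta),k)$ for $k$ bits, where $E=2^{\poly(n,m,1/\eta)}$ does not depend on $\delta$. Compare them with a uniform random number, revealing more digits as needed. More than $k+\log_2|\Omega|+O(1)$ digits are needed with probability at most $2^{-k}$. So this branch takes expected time $E\cdot\poly(T,\log(1/\delta),\log|\Omega|)$. Choosing $\delta$ to be a power of two near $1/E$ makes the total expected time polynomial. \qed

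\subsection{Proof of Lemma~\ref{lem:coin}}

Let $Z(t)$ be the average of $e^{tg}$ over $\Omega$. Then $(\ln Z)'(t)=\Ex_{\pi_t}[g]$ and $\KL(\pi_\lambda)=\lambda\Ex_{\pi_\lambda}[g]-\ln Z(\lambda)$. Hence
\[
\Delta:=\frac{\KL(\pi_\lambda)}\lambda=\Ex_{\pi_\lambda}[g]-\int_0^1\Ex_{\pi_{\tau\lambda}}[g]\,d\tau\ \in[0,a].
\]
Lemma~\ref{lem:gibbs} gives a coin for each of the two terms; for the second we draw the digits of a uniform $\tau$ on demand. Choosing at random between the complement of the first coin and the second coin gives bias $(1-\Delta)/2$.

Apply Fact~\ref{fact:huber} with $C=2(1-a)$ and $\epsilon=a$, and take the complement. This gives bias $a+(1-a)\Delta\le2a$. Apply it again with $C=1/4a$ and $\epsilon=1/2$, and take the complement. The resulting bias is
\[
\frac34-\frac{(1-a)\Delta}{4a}=\beta(\pi_\lambda).
\]
The expected number of calls to the sampler is $O(a^{-2})$, and Wald's identity bounds the total time. \qed

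\section{Finite Precision for Gaussian Rounding}\label{app:precision}

With probability at least $1-\xi/8$, all the shifts $b_i$ lie between $-O(\alpha\log(n/\xi))$ and $O(\sqrt{\log(n/\xi)})$. On the resulting ranges of arguments, the integrands in Section~\ref{sec:gauss} and their derivatives are bounded by $\poly(n,m,1/\xi)$, and so are the Lipschitz constants of $\psi$ and $a$. Riemann sums and bisection therefore evaluate all these functions to any inverse-polynomial accuracy in polynomial time.

Replace $\rho$ by a distribution with dyadic probabilities on a grid of inverse-polynomial mesh, and replace each $q_i$ by a close dyadic activation probability. Compute dyadic estimates $\tilde z_{ij}\ge0$ from below, and use them in the last two steps of Algorithm~\ref{alg:gauss}. This takes worst-case polynomial time. For a fine enough mesh, it can be coupled with the ideal scheme so that, with probability at least $1-\xi/4$,
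\[
z_{ij}-\frac{\xi}{4nm}\le\tilde z_{ij}\le z_{ij}\qquad\text{for all }i,j.
\]
If this holds and the ideal scheme has no overload, then neither does the finite one. Their conditional output distributions then differ by at most $\xi/4$ in total variation. Adding the overload probability $\xi/2$, the expected welfare is within $\xi V$ of $f(x)$.

\end{document}
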